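\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newtheorem*{existence}{Existence theorem}
\newtheorem*{bound}{Genus bound}
\newtheorem*{gluing}{Gluing theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}

\title{Genera of curves in abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A curve class on an abelian threefold has a type $(d_1,d_2,d_3)$. When $D=d_1d_2d_3$ is large, we show that on a general abelian threefold such a class contains a rigid curve of every geometric genus from $3$ to $(2-o(1))\sqrt D$. The constant $2$ is optimal: on a very general threefold, every curve in the class satisfies $(g-1)^2\leq 4D+(d_1d_2)^2$.

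On a very general principally polarized threefold, and for $d$ large, the geometric genera occurring in $d$ times the minimal class are exactly $3,\dotsc,1+\lfloor 3d(d+2)/4\rfloor$. In fixed genus we also prove an existence theorem valid on every abelian threefold, which is a version of Haupt's theorem for three holomorphic one-forms with discrete periods.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f:X\longrightarrow A$ be a map from a compact Riemann surface to a complex abelian threefold, obtained by integrating three linearly independent holomorphic one-forms. The homology class $\beta$ of $f$ is an alternating form on $H^1(A,\Z)$, namely $\beta(x,y)=\int_Xf^*x\wedge f^*y$. This form is \emph{positive}: it vanishes on $H^{1,0}(A)$, and $\sqrt{-1}\beta(v,\bar v)>0$ for nonzero $v\in H^{1,0}(A)$. A positive class is the same thing as a polarization of the dual of $A$, so it has a type $(d_1,d_2,d_3)$ with $d_1\mid d_2\mid d_3$, and the pairs $(A,\beta)$ of a given type have an irreducible $6$-dimensional moduli space. Throughout,
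\[D:=d_1d_2d_3\ .\]

By a \emph{curve} in $A$ we mean such a map $f$ which is birational onto its image, so the genus of $X$ is the geometric genus of $f(X)$. A curve is \emph{rigid} if $f$ is an immersion whose only first order deformations are translations. We ask which genera occur in a given class. The expected dimension of the space of curves modulo translation is $0$ in every genus, so counting parameters suggests no answer. Our main result is the following.

\begin{existence}
For each $\epsilon>0$ there is a $D_0$ so that, whenever $D\geq D_0$ and
\[3\leq g\leq (2-\epsilon)\sqrt D\ ,\]
a general pair $(A,\beta)$ of type $(d_1,d_2,d_3)$ has a rigid curve of genus $g$ and class $\beta$.
\end{existence}

In the other direction, an inequality of Bayer, Macr\`i and Stellari \cite{BMS} leads to the next statement.

\begin{bound}
If $A$ has Picard number $1$, every curve in $A$ of genus $g$ and type $(d_1,d_2,d_3)$ satisfies
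\[(g-1)^2\leq 4D+(d_1d_2)^2\ .\]
\end{bound}

So the constant $2$ can not be increased, and when $d_1d_2/d_3\to0$, the two statements determine the genera of curves on a very general threefold apart from $o(\sqrt D)$ values. At the opposite extreme are the types $(d,d,d)$. Here we obtain the exact list.

\begin{thm}\label{principal}
Let $(A,\theta)$ be a very general principally polarized abelian threefold. For all sufficiently large $d$, there is a curve of genus $g$ and class $d\theta^2/2$ in $A$ if and only if
\[3\leq g\leq 1+\left\lfloor\frac{3d(d+2)}4\right\rfloor\ .\]
\end{thm}

The upper bound in Theorem \ref{principal} is due to Macr\`i and Schmidt \cite{MS}; what we prove is that there are no gaps below it. The analogous existence theorem for primitive classes on abelian surfaces is in \cite{KLM}, and earlier bounds on the genus of curves in abelian varieties are in \cite{Debarre}. For threefolds, Colombo and Pirola \cite{CP} showed that curves whose Jacobian has a $3$-dimensional factor are dense in moduli. This produces curves of every genus, with no control of their class. Bryan, Oberdieck, Pandharipande and Yin \cite{BOPY} proposed formulae for the virtual number of curves in each class and genus.\footnote{In type $(1,1,d)$, the BPS numbers given by their formula are nonzero in genus $g\geq3$ precisely when $(g-1)^2\leq4d+1$, which agrees with our genus bound. A nonzero virtual count in genus $g$ does not by itself provide a curve of geometric genus $g$, and virtual counts play no part in our proofs.}

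The question can also be asked in terms of periods. Haupt \cite{Haupt} determined which cohomology classes on a closed oriented surface $\Sigma$ are represented by a holomorphic one-form for some complex structure, and Kapovich \cite{Kapovich} gave a proof using Ratner's theorem. D\'eev \cite{Deev} took up the corresponding problem for pairs and triples of classes. For a triple whose periods form a lattice, this asks for a map to one particular abelian threefold, which need not be general. We solve this when the lattice of integral classes has no short vector. For $x=v+\bar v\in H^1(A,\R)$ with $v\in H^{1,0}(A)$, put $\abs x_\beta^2:=\sqrt{-1}\beta(v,\bar v)$.

\begin{thm}\label{fixed genus}
Let $\Sigma$ have genus $g\geq4$. There is a constant $c(g)$ with the following property. Let $\beta$ be a positive class on any abelian threefold $A$, and suppose that $\abs x_\beta\geq c(g)$ for all nonzero $x\in H^1(A,\Z)$. Let $\phi:H^1(A,\Z)\longrightarrow H^1(\Sigma,\Z)$ have torsion-free cokernel and pull back the intersection form to $\beta$. Then for some complex structure on $\Sigma$, there is a rigid curve $f:\Sigma\longrightarrow A$ with $f^*=\phi$.
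\end{thm}

Our constants $D_0$ and $c(g)$ are not effective, and we do not show that our rigid curves are embedded. For types between the two extremes above, we leave open which genera beyond $(2-\epsilon)\sqrt D$ occur.

\

Section \ref{regular section} introduces regular curves and states a theorem for gluing them. In section \ref{Klein section} we find regular curves of genus exactly $2\sqrt D+1$ among the unramified covers of the Klein quartic, and show that its Jacobian has classes of every type with bounded shape. Section \ref{construction section} glues several of these covers to one curve of bounded genus, supplied by Theorem \ref{fixed genus}, which corrects both the class and the genus. This gives the existence theorem, and then Theorem \ref{principal}. The genus bound is proved in section \ref{bound section}.

Sections \ref{Klein section} and \ref{construction section} use only the statements from section \ref{regular section} and Theorem \ref{fixed genus}. Their proofs all rest on one period map, and are given together in section \ref{period section}.

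\section{Regular curves}\label{regular section}

Write $V:=H^{1,0}(A)$, so $V^*$ is the tangent space to $A$. We shall also use positive classes with real coefficients, and identify such a class with the Hermitian form $\sqrt{-1}\beta(v,\bar v)$ on $V$. Inequalities between classes, and the eigenvalues of one class relative to another, refer to these forms. The number $D=D(\beta)$ is the Pfaffian of $\beta$. It is therefore homogeneous of degree $3$, and an isogeny $u$ of degree $N$ satisfies
\begin{equation}\label{pfaffian}D(u_*\beta)=ND(\beta)\ .\end{equation}

\begin{defn}
A $3$-dimensional subspace $V\subset H^0(X,K_X)$ is regular if the multiplication map
\[V\otimes H^0(K_X)\longrightarrow H^0(K_X^2)\]
is surjective. A curve $f:X\longrightarrow A$ is regular if $f^*V$ is regular.
\end{defn}

A regular subspace has no base points, so a regular curve is an immersion, and has a Gauss map $X\longrightarrow\mathbb P^2$ recording its tangent direction. The multiplication map is Serre dual to $H^1(TX)\longrightarrow H^1(f^*TA)$. When this is injective, all sections of the normal bundle come from $H^0(f^*TA)=V^*$. So regular curves are rigid.

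\begin{claim}\label{deform}
If one pair $(A,\beta)$ has a regular curve of genus $g$ and class $\beta$, then so does a general pair of the same type.
\end{claim}

This is proved in section \ref{period map}. It allows us to work near a special threefold, on which $\beta$ decomposes into classes that do not remain algebraic under deformation. We need such classes in order to glue.

\begin{gluing}
Let $f_i:X_i\longrightarrow A$, for $i=0,\dotsc,r$, be regular curves of genus $g_i$ and class $\beta_i$, and let $\beta:=\sum\beta_i$. Let $\gamma$ be a positive class with three distinct eigenvalues relative to $\beta$. Assume the following.
\begin{enumerate}
\item For $i=1,\dotsc,r$, we have $\beta_i\equiv m_i\gamma$ modulo $\Q\beta$, with $m_i\neq0$.
\item $1\leq r\leq 2g_0-2$.
\item $\beta_r\neq\beta_i$ for $i<r$.
\end{enumerate}
Then some deformation of $(A,\beta)$ has a regular curve of genus $\sum g_i$ and class $\beta$.
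\end{gluing}

We prove this in section \ref{gluing section}. Theorem \ref{fixed genus} is proved in section \ref{lattice section}, in the stronger form that \emph{$f$ is regular and its Gauss map is birational onto its image}.

To apply Theorem \ref{fixed genus} we need a homomorphism $\phi$. Choose a basis $x_i,y_i$ of $H^1(A,\Z)$ in which the only nonzero pairings are
\begin{equation}\label{basis}\beta(x_i,y_i)=-\beta(y_i,x_i)=d_i\ ,\end{equation}
and let $a_j,b_j$ be a symplectic basis of $H^1(\Sigma,\Z)$. Send $x_i$ to $a_i$. Send $y_i$ to $b_i$ if $d_i=1$, and to $d_ib_i+a_{7-i}$ otherwise. This defines a suitable $\phi$ for every type when $g\geq6$, and for type $(1,1,d_3)$ when $g\geq4$.

\section{Calculations on the Klein quartic}\label{Klein section}

Let $C$ be the Klein quartic, embedded in its Jacobian $A_0$. Its class has type $(1,1,1)$. An automorphism of $C$ of order $7$ acts on $H^0(K_C)$ with eigenvalues $\zeta,\zeta^2,\zeta^4$, where $\zeta=e^{2\pi\sqrt{-1}/7}$. It follows that the ring of integers $\mathfrak o=\Z[\zeta+\zeta^2+\zeta^4]$ of $\Q(\sqrt{-7})$ acts on $A_0$, by scalars on the tangent space. As $\mathfrak o$ is a principal ideal domain,
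\[A_0\cong(\CC/\mathfrak o)^3\ .\]

Let $u:A_0\longrightarrow A_0$ be an isogeny of degree $N$. Then $C_u:=u^{-1}(C)$ is an unramified cover of $C$, which is connected because $H_1(C,\Z)=H_1(A_0,\Z)$. Its class $\gamma_u$ satisfies $u_*\gamma_u=N[C]$. So by (\ref{pfaffian}),
\begin{equation}\label{cover}D(\gamma_u)=N^2,\qquad g(C_u)=2N+1,\qquad \gamma_{ku}=k^4\gamma_u\end{equation}
for each positive integer $k$. The first two equations are the source of the constant $2$.

\begin{claim}\label{regular covers}
There is an integer $M\geq2$ so that $C_u$ is regular for all $u\in1+M\End(A_0)$.
\end{claim}

The pushforward of $\mathcal O_{C_u}$ to $C$ is the sum of the line bundles $P$ in a subgroup of $\Pic^0(C)$ of order $N$. The multiplication map of $C_u$ is accordingly the sum of the maps
\begin{equation}\label{twisted}H^0(K_C)\otimes H^0(K_C\otimes P)\longrightarrow H^0(K_C^2\otimes P)\ .\end{equation}
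For trivial $P$ this is surjective, because $C$ is a plane quartic. Suppose that $P$ does not lie on the surface $C-C=\{\mathcal O(p-q)\}$. Then $K_C\otimes P$ is a pencil without base points, so the kernel of (\ref{twisted}) is $H^0(P^{-1})=0$. Both sides have dimension $6$, so (\ref{twisted}) is again surjective.\footnote{This is the simplest case of the description of difference varieties as theta divisors in \cite{FMP}.} It now suffices to show that $C-C$ has only finitely many torsion points. We can then take $M$ divisible by all their orders, since $u\in1+M\End(A_0)$ has degree prime to $M$.

By Raynaud's theorem \cite{Raynaud}, a subvariety with infinitely many torsion points contains a translate of a nonzero abelian subvariety. The irreducible surface $C-C$ contains $0$ and generates $A_0$, so it is not itself such a translate. Suppose it contains a translate $E+t$ of an elliptic curve, and let $Z\subset C\times C$ be an irreducible curve mapping onto $E+t$. With $\pi:A_0\longrightarrow A_0/E$ the projection, $\pi(p)-\pi(q)=\pi(t)$ for $(p,q)\in Z$. The curve $\pi(C)$ generates $A_0/E$, so it has geometric genus at least $2$, and neither projection of $Z$ is constant.

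If $C\longrightarrow\pi(C)$ is birational, then translation by $\pi(t)$ induces an automorphism of $C$ with graph $Z$. This automorphism is nontrivial and fixes two independent one-forms. So whether or not $C\longrightarrow\pi(C)$ is birational, $C$ has a map of degree at least $2$ to a curve of genus at least $2$. By the Riemann--Hurwitz formula this is an unramified double cover. But an involution of a plane quartic fixes a line of the plane pointwise, and so has a fixed point. This contradiction proves Claim \ref{regular covers}.

\

Diagonal matrices give classes of every type on $A_0$, but their shapes degenerate. We need better representatives.

\begin{claim}\label{shape}
There is a compact set $\mathcal K$ of real positive classes on $A_0$, all with $D=1$, so that every type is the type of a class $D^{1/3}\kappa$ with $\kappa\in\mathcal K$.
\end{claim}

The dual of $A_0$ is also $(\CC/\mathfrak o)^3$, so positive classes correspond linearly to positive definite Hermitian $3\times3$ matrices $S$ over $\mathfrak o$, and the type is determined by
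\[\mathfrak o^3/S\mathfrak o^3\cong\bigoplus_i(\Z/d_i)^2\ .\]
After dividing by $d_1$, we may assume that the type is $(1,a,ab)$. Put $R:=(a^2b)^{1/3}$. Finitely many types can be represented by diagonal matrices, so we may also assume that $R$ is large. Choose primes
\[p\in[R,2R],\quad p\nmid 7ab,\qquad\text{and}\qquad \ell\in[\sqrt{pb},2\sqrt{pb}],\quad \ell\nmid7abp\ .\]
These exist because an integer of size at most $14R^4$ has boundedly many prime factors of size at least $\sqrt R$.

Modulo a prime other than $7$, every integer is the norm of an element of $\mathfrak o$. Also, every complex number is within distance $1$ of $\mathfrak o$. So there is a $w\in\mathfrak o$ with $\abs w^2\equiv-pb\pmod\ell$ and $\abs w\leq\ell$. Set
\[B:=\begin{pmatrix}\ell&w\\ \bar w&(\abs w^2+pb)/\ell\end{pmatrix},\qquad e:=\begin{pmatrix}\ell\\ \bar w\end{pmatrix}\ .\]
Then $\det B=pb$ and $\ell B\equiv ee^*\pmod p$. Choose $s\in\mathfrak o$ with $\ell\abs s^2\equiv-a\pmod p$, and $v\in\mathfrak o^2$ congruent to $se$ modulo $p$, with entries of absolute value at most $p$. Then $vv^*\equiv-aB\pmod p$, so
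\[S:=\begin{pmatrix}p&v^*\\ v&(vv^*+aB)/p\end{pmatrix}\]
has entries in $\mathfrak o$. Completing squares gives
\[S=U\operatorname{diag}(p,\ a\ell/p,\ ab/\ell)\,U^*\ ,\]
where $U$ is lower triangular with ones on the diagonal, and has uniformly bounded entries in $\mathfrak o[1/p\ell]$. The three diagonal entries lie in $[R/4,2R]$, so $S/R$ stays in a compact set of positive definite matrices. The determinant $a^2b$ is prime to $p\ell$, so we can compute the cokernel of $S$ after inverting $p\ell$. It is $\mathfrak o/a\oplus\mathfrak o/ab$, which proves Claim \ref{shape}.

\section{Constructing curves of every genus}\label{construction section}

We now prove the existence theorem. Fix $0<\epsilon<2$. By Claim \ref{deform}, for each type and genus in the stated range, we need only find one pair with a regular curve. Let $\beta=D^{1/3}\kappa$ be the class on $A_0$ given by Claim \ref{shape}. As $\mathcal K$ is compact, there is a $\rho>0$ independent of the type so that
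\begin{equation}\label{deep}\abs x_\beta^2\geq\rho D^{1/3}\quad\text{for all nonzero }x\in H^1(A_0,\Z)\ .\end{equation}

Choose $\eta>0$ so that
\[(1+\eta)^2(1-\epsilon/2)^{2/3}\leq1-\eta\ .\]
The group $(\End(A_0)\otimes\R)^\times=GL_3(\CC)$ acts transitively on real positive classes, and the rays through $1+M\End(A_0)$ are dense in $\End(A_0)\otimes\R$. So the classes $N^{-2/3}\gamma_u$, with $u$ as in Claim \ref{regular covers}, are dense among real positive classes with $D=1$. In particular, we can choose $u$ so that
\begin{equation}\label{choice}N^{-2/3}\gamma_u<(1+\eta)\kappa,\quad\text{and $\gamma_u$ has distinct eigenvalues relative to $\kappa$.}\end{equation}
These conditions are open in $\kappa$, so $u$ can be taken from a finite list depending only on $\epsilon$. The implied constants below therefore depend only on $\epsilon$.

\

Suppose first that $g$ is large. For each positive $k\equiv1\pmod M$, the curve $C_{ku}$ is regular, and has genus $2Nk^6+1$ and class $k^4\gamma_u$. We use up the genus greedily. Put $n_0:=g-6$. As long as $n_i>2N$, let $k_i$ be the largest such $k$ with $2Nk^6+1\leq n_i$, and put
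\[X_i:=C_{k_iu},\qquad g_i:=2Nk_i^6+1,\qquad n_{i+1}:=n_i-g_i\ .\]
The process stops at some $n_r$ with $0\leq n_r\leq2N$. Maximality of $k_i$ gives
\[n_1=O(g^{5/6})\qquad\text{and}\qquad n_{i+1}\leq\left(1-(1+M)^{-6}\right)n_i\ .\]
Hence $r=O(\log g)$ and $g_0=g-O(g^{5/6})$. The classes of $X_0,\dotsc,X_{r-1}$ add up to $m\gamma_u$, where $m:=\sum k_i^4$ satisfies
\[mN^{2/3}\leq\sum_{i<r}(n_i/2)^{2/3}\leq(g/2)^{2/3}+O(g^{5/9})\ .\]
So there is a $g_*$ depending only on $\epsilon$ such that, for $g\geq g_*$, we have $1\leq r\leq2g_0-2$ and $mN^{2/3}\leq(1+\eta)(g/2)^{2/3}$. If also $g\leq(2-\epsilon)\sqrt D$, then (\ref{choice}) gives
\[m\gamma_u\leq(1+\eta)^2(1-\epsilon/2)^{2/3}D^{1/3}\kappa\leq(1-\eta)\beta\ .\]

What remains is the integral class $\beta_r:=\beta-m\gamma_u\geq\eta\beta$, and the genus $g_r:=6+n_r$. This genus is bounded, so by (\ref{deep}) and Theorem \ref{fixed genus}, once $D$ is large enough $A_0$ contains a regular curve $X_r$ of genus $g_r$ and class $\beta_r$. The gluing theorem applies to $X_0,\dotsc,X_r$ with $\gamma=\gamma_u$. Indeed $m_i=k_i^4$ for $i<r$ and $m_r=-m$, while $\beta_r$ is the only one of our classes which is not proportional to $\gamma_u$. The result is a regular curve of genus $g$ and class $\beta$.

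\

For $6\leq g<g_*$, apply Theorem \ref{fixed genus} directly to $(A_0,\beta)$, using (\ref{deep}).

For $g=4$ or $5$, note that $d_3\geq D^{1/3}$ is large. So Claim \ref{shape} and Theorem \ref{fixed genus} give a regular curve of genus $g$ and type $(1,1,d_3)$ in $A_0$, with birational Gauss map. In a basis (\ref{basis}) for its class, the sublattice of $H^1(A_0,\Z)$ spanned by $x_1,x_2,x_3,d_1y_1,d_2y_2,y_3$ defines an isogeny $A_0\longrightarrow A$ which sends this class to one of type $(d_1,d_2,d_3)$. Composing with an isogeny does not change the Gauss map, so the composite is still birational onto its image, and is a regular curve in $A$. For $g=3$, do the same with $C$ itself, multiplying each $y_i$ by $d_i$. This completes the proof of the existence theorem.

\subsection{Principal polarizations}

\

Next we prove Theorem \ref{principal}. A very general $(A,\theta)$ has Picard number $1$, so it is simple, and every irreducible curve in it has geometric genus at least $3$. For such an $A$, the theorem of \cite{MS} says that an integral curve $Y$ of arithmetic genus $p_a$ satisfies
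\[\frac{p_a-1}6\leq\frac{\delta(\delta+1)}2,\qquad\text{where }\delta:=\frac{\theta\cdot Y}6\ .\]
In our case $\delta=d/2$, which gives the upper bound. The existence theorem covers $3\leq g\leq d^{3/2}$ when $d$ is large, so it remains to prove the following.

\begin{claim}\label{Severi}
Let $A$ be the Jacobian of a smooth plane quartic $Q$, and let $d\geq4$. There is a curve of class $d\theta^2/2$ in $A$ of every genus $g$ with $6d-5\leq g\leq1+\lfloor3d(d+2)/4\rfloor$.
\end{claim}

We use Severi's method of smoothing nodes on the theta divisor $\Theta=\Sym^2Q$. Here $h^0(K_\Theta)=3$, and the canonical map sends $p+q$ to the line $\overline{pq}$, regarded as a point of the dual plane. This map is \'etale over lines transverse to $Q$, and is invariant under the involution $\iota$ sending $p+q$ to the residual pair of points. For $p\in Q$, the curves $p+Q$ and $\iota(p+Q)$ have class $\theta^2/2$ in $A$. On either of them $K_\Theta$ restricts to $K_Q(-p)$, so all its sections are pulled back from the line dual to $p$.

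Choose general points $p_1,\dotsc,p_d\in Q$. Let $Y_i$ be $p_i+Q$ for odd $i$, and $\iota(p_i+Q)$ for even $i$. The curves $Y_i$ and $Y_j$ meet only over $\overline{p_ip_j}$, and they meet transversely. They do so once if $i$ and $j$ have the same parity, and twice otherwise. So $Y:=\bigcup Y_i$ is nodal, with $\binom d2+\lfloor d^2/4\rfloor$ nodes. For a set $T$ of nodes, let $Y_T$ be obtained by normalizing $Y$ at the nodes outside $T$. Its arithmetic genus is $1+2d+\abs T$. When $T$ is the set of all nodes, this is $1+\lfloor3d(d+2)/4\rfloor$.

Let $T'$ consist of the node joining $Y_1$ to $Y_3$, together with one node joining each other component to $Y_1$ and one joining it to $Y_3$. The sections of $K_\Theta$ on $Y_1\cup Y_3$ form a $3$-dimensional space, and a section on any other $Y_i$ is determined by its values at the two chosen nodes. Hence
\begin{equation}\label{three}H^0(Y_T,K_\Theta)=H^0(\Theta,K_\Theta)\end{equation}
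whenever $T\supset T'$. Construct $T''$ in the same way from $Y_2$ and $Y_4$. As components of opposite parity meet twice, we may choose $T''$ disjoint from $T'$. Each has $2d-3$ elements, so for $g$ as in Claim \ref{Severi}, there is a $T\supset T'\cup T''$ for which $Y_T$ has arithmetic genus $g$. Equation (\ref{three}) holds for this $T$, and continues to hold after any one node is removed from $T$.

Applied to $Y$ itself, (\ref{three}) says that $Y$ is semiregular. So the Hilbert scheme of $\Theta$ is smooth at $Y$, with tangent space $H^0(\mathcal O_Y(Y))$; see \cite{KS}. The derivative of the smoothing parameter of a node is evaluation at that node. If $\mathcal I\subset\mathcal O_Y$ is the ideal of the nodes outside $T$, then adjunction and Serre duality on $Y_T$ give
\[h^1(\mathcal I(Y))=h^0(Y_T,K_\Theta)=3=h^1(\mathcal O_Y(Y))\ .\]
So the smoothing parameters of the nodes outside $T$ have independent derivatives. For the same reason, they remain independent when we include any one node of $T$. We can therefore deform $Y$ so that exactly the nodes in $T$ are smoothed. The normalization of the deformed curve is a smoothing of the connected curve $Y_T$, so it is irreducible of genus $g$. This proves Claim \ref{Severi} and Theorem \ref{principal}.

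\section{The genus bound}\label{bound section}

Suppose that $A$ has Picard number $1$. In the basis (\ref{basis}), the class $h:=\sum(d_3/d_i)\,x_i\wedge y_i$ is proportional to the inverse of $\beta$, so it is a Hodge class. It is primitive and satisfies
\begin{equation}\label{degrees}h\cdot\beta=3d_3,\qquad h^3=\frac{6d_3^2}{d_1d_2}\ ,\end{equation}
so it is the ample generator of the N\'eron--Severi group.

We use tilt stability as in \cite{BMS}. For $b\in\R$ write $\ch^b:=e^{-bh}\ch$, and let $\operatorname{Coh}^b(A)$ be the tilt of the category of coherent sheaves at slope $b$. For $\alpha>0$, an object of this category has tilt slope
\[\nu_{\alpha,b}:=\frac{h\ch_2^b-\frac{\alpha^2}2h^3\ch_0}{h^2\ch_1^b}\ ,\]
which is $+\infty$ when the denominator vanishes. Theorems 1.1 and 4.2 of \cite{BMS} say that every $\nu_{\alpha,b}$-semistable object on a polarized abelian threefold satisfies
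\begin{equation}\label{BG}\alpha^2\left((h^2\ch_1)^2-2(h^3\ch_0)(h\ch_2)\right)+4(h\ch_2^b)^2-6(h^2\ch_1^b)\ch_3^b\geq0\ .\end{equation}

Let $\mathcal I$ be the ideal sheaf of an integral curve of class $\beta$ and arithmetic genus $p_a$, so $\ch(\mathcal I)=(1,0,-\beta,p_a-1)$. Take $b=-1/q$ with $q$ a positive integer. On $\operatorname{Coh}^b(A)$, the function $h^2\ch_1^b$ takes values in $(h^3/q)\Z_{\geq0}$, and $\mathcal I$ attains its least positive value.\footnote{This way of ruling out walls is from section 7 of \cite{BMT}.} So in a short exact sequence with $\mathcal I$ in the middle, $h^2\ch_1^b$ vanishes on the subobject or on the quotient. A subobject of $\mathcal I$ is a sheaf. If $h^2\ch_1^b$ vanishes on it, then it is supported in codimension at least $2$, so it maps to $\mathcal I$ by zero, and must itself be zero. Every nontrivial quotient therefore has slope $+\infty$, and $\mathcal I$ is semistable for all $\alpha$.

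Letting $\alpha\to0$ in (\ref{BG}) gives
\[4\left(\frac{h^3}{2q^2}-h\cdot\beta\right)^2\geq\frac{6h^3}q\left(p_a-1-\frac{h\cdot\beta}q+\frac{h^3}{6q^3}\right)\ .\]
Using (\ref{degrees}), this becomes
\[p_a-1\leq qd_1d_2+\frac{d_3}q\ .\]
Choose $q$ so that $q(q-1)\leq d_3/(d_1d_2)\leq q(q+1)$. The two terms on the right then differ by at most $d_1d_2$, and their product is $D$, so the square of their sum is at most $4D+(d_1d_2)^2$. As $g\leq p_a$, this is the genus bound.

\section{Proofs using periods}\label{period section}

It remains to prove Claim \ref{deform}, the gluing theorem, and the strong form of Theorem \ref{fixed genus}.

\subsection{The period map}\label{period map}

\

Let $\Sigma$ have genus $g\geq3$, and let $H:=H^1(\Sigma,\CC)$, with intersection form $\langle\cdot,\cdot\rangle$. The isotropic $3$-planes in $H$ form a manifold $I$ of dimension $6g-12$. Take a family of marked curves over a manifold of dimension $3g-3$. Let $F\subset H$ be its bundle of holomorphic one-forms, and let $\mathcal G$ be the bundle of $3$-planes in $F$. Then $\mathcal G$ also has dimension $6g-12$, and forgetting the curve gives a holomorphic map
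\[\Pi:\mathcal G\longrightarrow I\ .\]

A tangent vector to $I$ at $V$ is a map $\lambda:V\longrightarrow H/V$ for which $\langle\lambda v,v'\rangle$ is symmetric. It determines a bilinear form $b_\lambda(v,\eta):=\langle\lambda v,\eta\rangle$ on $V\times F$. The derivative of $\Pi$ identifies the tangent space to a fiber of $\mathcal G$ with the space of $\lambda$ for which $b_\lambda=0$. For a tangent vector to $\mathcal G$ with Kodaira--Spencer class $\xi\in H^0(K_X^2)^*$, the usual formula for the variation of periods gives
\begin{equation}\label{Rauch}b_\lambda(v,\eta)=\xi(v\eta)\end{equation}
up to a nonzero constant. So $\Pi$ is a local isomorphism at $(X,V)$ if and only if the Kodaira--Spencer map is an isomorphism and $V$ is regular.\footnote{This calculation also underlies \cite{CP} and \cite{Deev}.}

To prove Claim \ref{deform}, let $f:X\longrightarrow A$ be regular, and use the family over Teichm\"uller space. A pair $(A',\beta)$ near $(A,\beta)$ is given by a $\beta$-isotropic $3$-plane $V'\subset H^1(A,\CC)$ near $V$. Then $f^*V'\in I$ is near $f^*V$, so it is a regular space of one-forms on a curve $X'$ near $X$. Integrating these forms gives a map $f':X'\longrightarrow A'$ of class $\beta$. There is a point of $X$ at which $f$ is immersive and which is the only point of its fiber. This persists in a proper family, so $f'$ is birational onto its image. The locus of pairs having a regular curve of genus $g$ and class $\beta$ is constructible, and we have shown that it contains an open set in the classical topology. It therefore contains a dense Zariski open set.

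\subsection{Gluing}\label{gluing section}

\

We use the notation of the gluing theorem. The idea is to open $r$ nodes, and to balance the size and position of each neck against the failure of $\beta_i$ to remain a Hodge class.\footnote{Arguments of this kind are familiar from Traizet's constructions of periodic minimal surfaces \cite{Traizet}.}

Choose a general $\omega\in V$. Each $f_i^*\omega$ has simple zeros, because $f_i^*V$ has no base points. Choose distinct zeros $q_1,\dotsc,q_r$ of $f_0^*\omega$. The Gauss image of $X_i$ is not a line, so it meets the general line $\omega=0$ in at least two points. For each $i\geq1$, we can therefore choose a zero $p_i$ of $f_i^*\omega$ so that the tangent vectors $\dot f_i(p_i)$ and $\dot f_0(q_i)$ are independent. They span $\ker\omega$. Translate $f_i$ so that $f_i(p_i)=f_0(q_i)$, and identify $p_i$ with $q_i$. We obtain a nodal curve $X$ of compact type and genus $g=\sum g_i$, with a map $f$ to $A$. Here $H=\bigoplus H^1(X_i,\CC)$, and $\phi:=f^*$ pulls back the intersection form to $\beta$. We identify $V$ with $\phi V$.

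Deform $X$ with the following $3g-3$ parameters: $y$ for the moduli of the components, $z$ for the positions of all $p_i$ and $q_i$, and plumbing parameters $t=(t_1,\dotsc,t_r)$. As $X$ has compact type, $F\subset H$ is holomorphic in all these parameters, so $\mathcal G$ and $\Pi$ are still defined. When $t=0$, the space $F$ is the sum of the spaces of one-forms on the components, and does not depend on $z$. By \cite[Corollary 2]{Yamada}, the derivative of the periods with respect to $t_i$ at $t=0$ is the symmetric form
\begin{equation}\label{plumbing}(\eta,\eta')\longmapsto c\left(\eta(p_i)\eta'(q_i)+\eta(q_i)\eta'(p_i)\right)\end{equation}
on $F$. Here $c\neq0$ is a constant, and $\eta(p_i)$ and $\eta(q_i)$ are the values, in the plumbing coordinates, of the components of $\eta$ on $X_i$ and $X_0$.

Choose fiber coordinates $e$ on $\mathcal G$ and put $w:=(y,e,t)$, arranging that $\Pi(z,0)=\phi V$ for all $z$. Use a chart to identify a neighborhood of $\phi V$ in $I$ with a neighborhood of $0$ in its tangent space. Then $\Pi(z,sw)/s$ extends holomorphically to $s=0$, where it equals
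\[\Psi(z,w):=\partial_w\Pi(z,0)\,w\ .\]

To understand $\Psi$, define a linear map $\alpha:T_{\phi V}I\longrightarrow(\wedge^2V^*)^r$ by
\[\alpha_i(\lambda)(v,v'):=b_\lambda(v,f_i^*v')-b_\lambda(v',f_i^*v),\qquad i=1,\dotsc,r\ ,\]
where $f_i^*v$ is extended by zero to the other components. By (\ref{Rauch}), $\Psi(z,\cdot)$ sends the $(y,e)$ directions into $\ker\alpha$. It is injective on these directions because every $f_i$ is regular. By (\ref{plumbing}),
\begin{equation}\label{force}\alpha_i(\Psi(z,w))=c\,t_i\,\dot f_0(q_i)\wedge\dot f_i(p_i)\ .\end{equation}

Regard the right hand side as a map from the three variables $(t_i,p_i,q_i)$ to $\wedge^2V^*$. At our chosen points, and for $t_i\neq0$, this map is a local isomorphism. Indeed, a nearby element of $\wedge^2V^*$ determines a one-form near $\omega$ up to scale. Its simple zeros determine $p_i$ and $q_i$, and then $t_i$, so the map has a holomorphic right inverse. In particular $\alpha$ is surjective, so $\ker\alpha$ has dimension $6g-12-3r$, which is the number of coordinates $(y,e)$.

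Let $\delta$ generate $\wedge^2\ker\omega$. We have shown that if every $\alpha_i(\lambda)$ is a nonzero multiple of $\delta$, then $\lambda=\Psi(z^0,w^0)$ at a point where $\Psi$ is a local isomorphism and every $t_i$ is nonzero.

\

We now deform $(A,\beta)$ in such a direction. Choose a basis $v_j$ of $V$ which is orthonormal for $\beta$ and diagonalizes $\gamma$, with eigenvalues $\mu_j$. For a symmetric matrix $\sigma$, the vectors $v_j+s\sum_k\sigma_{jk}\bar v_k$ span a $\beta$-isotropic space $V_s$, which for small $s$ defines a pair $(A_s,\beta)$. Let $\lambda$ be the derivative of $\phi V_s$ at $s=0$. Then
\[b_\lambda(v_j,f_i^*v_l)=\sum_k\sigma_{jk}\,\beta_i(\bar v_k,v_l)\ .\]
A multiple of $\beta$ contributes a symmetric term, so
\[\alpha_i(\lambda)(v_j,v_l)=\sqrt{-1}\,m_i(\mu_l-\mu_j)\sigma_{jl}\ .\]
The $\mu_j$ are distinct, so we can choose $\sigma$ with $\alpha_i(\lambda)=m_i\delta$ for all $i\geq1$.

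Divide the equation $\Pi(z,sw)=\phi V_s$ by $s$. By the implicit function theorem, it has a solution $(z(s),w(s))$ near $(z^0,w^0)$, at which its Jacobian is invertible. For small $s\neq0$ all plumbing parameters are nonzero, so the corresponding curve $X(s)$ is smooth. Moreover $\Pi$ is a local isomorphism there, so $\phi V_s$ is a regular space of one-forms on $X(s)$. Integrating them gives a map $X(s)\longrightarrow A_s$ of class $\beta$.

These forms have no periods around the necks, so the maps converge uniformly to $f$ as $s\to0$. By hypothesis (3), the image of $X_r$ differs from the images of the other components. So a general point of $X_r$ is the only point in its fiber of $f$, and $f$ is immersive there. As before, it follows that $X(s)\longrightarrow A_s$ is birational onto its image. This completes the proof of the gluing theorem.

\subsection{Curves of fixed genus}\label{lattice section}

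\

Let $g\geq4$. Call $V\in I$ \emph{realized} if, for some complex structure on $\Sigma$, it is a regular space of one-forms defining a birational map onto a plane curve. To prove the strong form of Theorem \ref{fixed genus}, we must show that $\phi H^{1,0}(A)$ is realized. By section \ref{period map}, the set of realized planes is open. It is invariant under $\Gamma:=\Sp(2g,\Z)$, because the mapping class group surjects onto $\Gamma$. In section \ref{example} we exhibit one realized plane $V_*$. The remainder of the proof is an equidistribution argument.\footnote{Unipotent dynamics was applied to periods of one-forms in \cite{Kapovich}. Our use of limits of closed orbits to embed one lattice in another follows the approach to quadratic forms in \cite{EV}.}

Let $G:=\Sp(2g,\R)$, and regard $G/\Gamma$ as the space of self-dual lattices in $H_\R$. Measure covolumes using a Euclidean metric compatible with the symplectic form. We use two theorems about unipotent one-parameter subgroups of $G$.
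\begin{itemize}
\item (Nondivergence; see \cite[section 5]{KM}.) For each $\epsilon>0$ there is a compact subset of $G/\Gamma$ with the following property. If a lattice has no rational subspace of covolume less than $1$ which is invariant under a given unipotent flow, then its orbit spends asymptotically at least the fraction $1-\epsilon$ of its time in that compact set.
\item (Mozes and Shah, \cite[Theorem 1.1]{MozesShah}.) Let $\mu_n\to\mu$ be probability measures on $G/\Gamma$, with each $\mu_n$ invariant and ergodic under a unipotent flow. Let $G'$ be the stabilizer of $\mu$, and let $\Delta\in\operatorname{supp}\mu$. Then there are $h_n\to1$ in $G$ so that $h_n\Delta\in\operatorname{supp}\mu_n\subset h_nG'\Delta$ for large $n$.
\end{itemize}

Put $W:=(V_*+\bar V_*)\cap H_\R$. Let $L:=\Sp(W^\perp)$ be the subgroup of $G$ fixing $W$ pointwise, where $\perp$ denotes the symplectic complement. Choose an open neighborhood $U$ of $1\in G$ so that $hV_*$ is realized for all $h\in U$.

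Suppose that the theorem fails. Then there are $(A_n,\beta_n,\phi_n)$ for which $V_n:=\phi_nH^{1,0}(A_n)$ is not realized, although the length of the shortest nonzero vector of $H^1(A_n,\Z)$ tends to infinity. By Witt's theorem $V_n=g_nV_*$ for some $g_n\in G$. Put $\Delta_n:=g_n^{-1}H_\Z$. The orbit $L\Delta_n$ misses the open set $U^{-1}\Gamma/\Gamma$, for if $l\Delta_n=h^{-1}H_\Z$, then $hlg_n^{-1}\in\Gamma$ sends $V_n$ to $hV_*$.

The subspaces $W$ and $W^\perp$ are rational for $\Delta_n$. So $L\Delta_n$ is closed, and carries an $L$-invariant probability measure $\mu_n$. By Moore's theorem, $\mu_n$ is ergodic under a fixed nontrivial unipotent subgroup $\{u_t\}\subset L$. We shall obtain a contradiction by showing that a subsequence of the $\mu_n$ converges to the $G$-invariant measure.

\begin{claim}\label{covolume}
The least covolume of an $L$-invariant, $\Delta_n$-rational subspace $0\neq P\neq H_\R$ tends to infinity with $n$.
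\end{claim}

An $L$-invariant subspace is either contained in $W$ or contains $W^\perp$. As $\phi_n$ has torsion-free cokernel, $\Delta_n\cap W=g_n^{-1}\phi_nH^1(A_n,\Z)$. The map $g_n^{-1}\phi_n$ carries $\abs{\,\cdot\,}_{\beta_n}$ to a fixed norm on $W$, so the length of the shortest nonzero vector of $\Delta_n\cap W$ tends to infinity. Minkowski's theorem then proves the claim for $P\subset W$. If $P\supset W^\perp$, then $P^\perp\subset W$, and $P$ and $P^\perp$ have equal covolume because $\Delta_n$ is self-dual. This proves Claim \ref{covolume}.

\

For a given subspace $P$, the set of $l\in L$ for which $l^{-1}u_tl$ preserves $P$ is real analytic, so it is either null or all of $L$. In the second case $P$ is $L$-invariant, since the conjugates of $\{u_t\}$ generate $L$. There are only countably many rational subspaces. So for almost every $l$, each $u_t$-invariant rational subspace of $l\Delta_n$ is $L$-invariant, and has the same covolume for $l\Delta_n$ as for $\Delta_n$. Claim \ref{covolume}, nondivergence and the ergodic theorem now show that no mass escapes. After passing to a subsequence, $\mu_n$ converges to a probability measure $\mu$.

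Take $G'$, $\Delta$ and $h_n$ from the theorem of Mozes and Shah. For large $n$ we have $h_n^{-1}Lh_n\Delta\subset G'\Delta$. As $L$ is connected and the stabilizer of $\Delta$ is countable, $h_n^{-1}Lh_n\subset G'$. Identify the Lie algebra of $G$ with $\Sym^2H_\R$ under the Poisson bracket. Then the Lie algebra $\mathfrak g'$ of $G'$ contains $\Sym^2P_n$, where $P_n:=h_n^{-1}W^\perp$. Each $P_n$ is $\Delta$-rational, because $h_n\Delta\in L\Delta_n$. The $P_n$ converge to the symplectic subspace $W^\perp$, so after discarding finitely many, no two of them are orthogonal.

The sum $P$ of the $P_n$ is all of $H_\R$. Otherwise $h_nP$ would be a proper subspace containing $W^\perp$, hence $L$-invariant. It would be rational of bounded covolume for $h_n\Delta$, and so for $\Delta_n$, contrary to Claim \ref{covolume}.

Finally, suppose that $\mathfrak g'$ contains $\Sym^2P'$ and $\Sym^2P''$, where $P'$ and $P''$ are not orthogonal. The identity $\{x^2,y^2\}=4\langle x,y\rangle xy$ shows that $xy\in\mathfrak g'$ for a dense set of $(x,y)\in P'\times P''$, so $\mathfrak g'$ contains $\Sym^2(P'+P'')$. Adding the $P_n$ one at a time gives $\mathfrak g'=\Sym^2H_\R$. So $\mu$ is $G$-invariant, and $\mu_n(U^{-1}\Gamma/\Gamma)>0$ for large $n$. This is the required contradiction.

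\subsection{One realized plane}\label{example}

\

We still owe the plane $V_*$, which comes from a classical argument of Petri. Let $X$ be non-hyperelliptic of genus $g\geq4$, and let $Z$ be the sum of $g-2$ general points. Then $K_X(-Z)$ is a pencil without base points, so the kernel of
\[H^0(K_X(-Z))\otimes H^0(K_X)\longrightarrow H^0(K_X^2(-Z))\]
is $H^0(\mathcal O(Z))$, which has dimension $1$. The target has dimension $2g-1$, so this map is surjective. Add to the pencil a form $\omega$ which vanishes nowhere on $Z$. As $H^0(K_X)$ surjects onto $K_X\rvert_Z$, the space $\omega H^0(K_X)$ surjects onto $K_X^2\rvert_Z$. The resulting $3$-plane is therefore regular, and so is a general $3$-plane in $H^0(K_X)$. A general projection of the canonical curve to $\mathbb P^2$ is birational onto its image, so a general $3$-plane is realized. This completes the proof of Theorem \ref{fixed genus}.

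\end{document}
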